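\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\GG}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\val}[1]{[\![#1]\!]}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
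\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{The M\'ezard--Parisi formula and the weights of Bethe states\\ on the Bethe lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Coja-Oghlan and Perkins proved that the Boltzmann distribution of a spin system on a random regular graph splits into few Bethe states. Under a convexity condition they also expressed the free energy through an implicit variational problem. We sharpen both results. Under the same condition the free energy is given by the M\'ezard--Parisi formula, and $r$ levels with equally spaced Parisi parameters determine it up to $O(r^{-2})$. Moreover, for all system sizes $n$ outside a set of density zero, the Bethe free energy of each single state equals $\log Z+o(n)$. In both results one of the two inequalities holds without convexity and for all $n$. Applications include the Bethe lattice spin glass, and the independence ratio and maximum cut of random regular graphs of any degree.
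\hfill{\em MSC: 05C80, 82B44}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The cavity method on the Bethe lattice}
The random $d$-regular graph, or Bethe lattice, is the setting in which M\'ezard and Parisi~\cite{MP} developed the cavity method for diluted spin glasses. Their theory makes three assertions (see also \cite[Chapter 19]{MM}). First, the Boltzmann distribution is a mixture of \emph{Bethe states}, each described by a fixed point of Belief Propagation. Second, the contribution of a state to the partition function is the exponential of the Bethe free energy of its fixed point. Third, the free energy is obtained by optimizing a functional of a hierarchy of message distributions. This last assertion is the \emph{M\'ezard--Parisi formula}.

Coja-Oghlan and Perkins~\cite{CP} proved the first assertion for a large class of models. Under a convexity condition called {\bf POS} they also identified the free energy as a minimum over an implicitly defined set of random kernels, and left the hierarchical structure open. In 2026, OpenAI~\cite{OAI} and Panchenko~\cite{P1,P2} proved the M\'ezard--Parisi formula for models of Erd\H os--R\'enyi type.

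This paper deals with the second and third assertions on the Bethe lattice. We prove the M\'ezard--Parisi formula for every model that satisfies {\bf POS}, with an error bound in the number of levels. For the same models we prove that each state of the decomposition carries its Bethe weight, for almost all system sizes. The general statements are Theorems~\ref{thm:bethe} and~\ref{thm:MP}. We begin with examples.

\subsection{The diluted spin glass}\label{sec:sg}
Let $\GG$ be a uniformly random simple $d$-regular graph on $n$ vertices, $d\geq3$. Attach independent standard Gaussians $J_e$ to its edges and let
\[Z_\beta(\GG)=\sum_{\sigma\in\{\pm1\}^n}\exp\Big(\beta\sum_{vw\in E(\GG)}J_{vw}\sigma_v\sigma_w\Big).\]

We define the M\'ezard--Parisi hierarchy for any finite set $\Omega$ of spins. Let $\cX_0=\Omega$, and let $\cX_{i+1}$ be the compact space of probability measures on $\cX_i$, with the weak topology. Thus $\cX_1$ consists of messages, $\cX_2$ of distributions of messages, and so on. A \emph{trial} of depth $r$ consists of $\zeta\in\cX_{r+1}$ and exponents $1=m_1\geq\dots\geq m_r>0$. For $f:\Omega^D\to(0,\infty)$ define continuous functions $U_i:\cX_i^D\to\mathbb R$ and a number $\val f_{\zeta,m}$ by
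\begin{equation}\label{eq:val}
U_0=\log f,\qquad U_i(\pi_1,\dots,\pi_D)=\frac1{m_i}\log\int e^{m_iU_{i-1}}\dd(\pi_1\otimes\dots\otimes\pi_D),\qquad \val f_{\zeta,m}=\int U_r\dd\zeta^{\otimes D}.
\end{equation}
We write $\val f_\zeta$ when the exponents are equally spaced, $m_i=1-(i-1)/r$. Depth $1$ is the replica symmetric ansatz, and depth $r$ is the ansatz with $r-1$ steps of replica symmetry breaking.

\begin{theorem}\label{thm:sg}
Let $z(\sigma)=2\cosh(\beta\sum_{i\leq d}J_i\sigma_i)$ and $y(\sigma)=\exp(\beta J_1\sigma_1\sigma_2)$, with independent standard Gaussians $J_i$. For all $d\geq3$ and $\beta>0$ there is $C$ such that for every $r\geq1$,
\[0\leq\min_{\zeta\in\cX_{r+1}}\E\Big[\val z_\zeta-\frac d2\val y_\zeta\Big]-\lim_{n\to\infty}\frac1n\E\log Z_\beta(\GG)\leq\frac C{r^2}.\]
\end{theorem}

\subsection{Independent sets and cuts}
Ding, Sly and Sun~\cite{DSS} found the independence ratio of $\GG$ for large $d$, where one step of symmetry breaking suffices. For small $d$ infinitely many steps are expected, and several steps have been used to derive upper bounds~\cite{Har,LO}. The following formulas hold for all degrees. Write $\alpha(\GG)$ for the independence number and $\mathrm{MC}_q(\GG)$ for the size of a maximum $q$-cut.

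\begin{corollary}\label{cor:ground}
Let $d\geq3$ and $I(z,y)=\inf\beta^{-1}(\val{z}_\zeta-\frac d2\val{y}_\zeta)$, with the infimum over $\beta>0$, $r\geq1$ and $\zeta\in\cX_{r+1}$.
\begin{enumerate}[(i)]
\item With $\Omega=\{0,1\}$, $z=1+e^{\beta(1-\sigma_1-\dots-\sigma_d)}$ and $y=e^{-\beta\sigma_1\sigma_2}$, we have $\E[\alpha(\GG)]/n\to I(z,y)$.
\item With $\Omega=[q]$, $z=\sum_{\chi\in[q]}e^{-\beta|\{i\leq d:\sigma_i=\chi\}|}$ and $y=e^{-\beta\one\{\sigma_1=\sigma_2\}}$, we have $\E[\mathrm{MC}_q(\GG)]/n\to d/2+I(z,y)$.
\end{enumerate}
\end{corollary}

\subsection{Organization}
Section~\ref{sec:results} states the general results and discusses earlier work. Section~\ref{sec:prelim} collects tools. Section~\ref{sec:states} constructs the Bethe states and bounds their weights from above. Sections~\ref{sec:upper} and~\ref{sec:lower} prove the two halves of the M\'ezard--Parisi formula, and Section~\ref{sec:lower} ends with the matching bound on the weights. Section~\ref{sec:app} treats the examples.

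\section{Random factor graphs}\label{sec:results}

\subsection{Definitions}
We use the model of~\cite{CP}. Fix $d\geq3$, $k\geq2$, a finite set $\Omega$ and a distribution $p>0$ on $\Omega$. Fix also a random function $\psi:\Omega^k\to(0,1]$ whose law is invariant under permutations of the $k$ arguments. We assume that
\begin{equation}\label{eq:moment}
B=-\log\min_\sigma\psi(\sigma)\qquad\text{satisfies}\qquad\E e^{tB}<\infty\quad\text{for all }t>0.
\end{equation}
This is weaker than the assumption $\E\exp(1/\min\psi)<\infty$ of~\cite{CP}, and it admits Gaussian couplings. Throughout, $n$ ranges over the \emph{admissible} integers, those with $k\mid dn$, and we put $\kappa=d(k-1)/k$.

The factor graph $G=G(n)$ has $n$ variable nodes with $d$ clones each and $dn/k$ constraint nodes with $k$ clones each. The two sets of clones are matched uniformly at random, and each constraint $a$ receives an independent copy $\psi_a$ of $\psi$. Let $\partial u$ be the set of neighbors of a node $u$. Let $\nabla v$ consist of the variable $v$ and all variables that share a constraint with $v$. Put
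\[Z(G)=\sum_{\sigma\in\Omega^n}\prod_vp(\sigma_v)\prod_a\psi_a(\sigma_{\partial a}),\qquad\mu_G(\sigma)=\frac1{Z(G)}\prod_vp(\sigma_v)\prod_a\psi_a(\sigma_{\partial a}),\qquad F_n=\frac1n\E\log Z(G(n)).\]

The convexity condition of~\cite{CP} reads as follows. Given measurable $\mu,\mu':[0,1]^2\to\cX_1$ and independent uniform $x_1,\dots,x_k\in[0,1]$, let
\[u_j=1-\sum_{\sigma\in\Omega^k}\psi(\sigma)\int_0^1\prod_{i\leq j}\mu_{s,x_i}(\sigma_i)\prod_{i>j}\mu'_{s,x_i}(\sigma_i)\dd s.\]
The condition is that
\begin{equation}\tag{\bf POS}
\E[u_k^\ell]+(k-1)\E[u_0^\ell]\geq k\,\E[u_1^\ell]\qquad\text{for all }\mu,\mu'\text{ and all }\ell\geq1.
\end{equation}

\subsection{Bethe states}
Let $\emptyset\neq S\subset\Omega^n$ and $\nu=\mu_G(\,\cdot\mid S)$. The \emph{message} $\mu_{v\to a}$ given $S$ is the law of $\sigma_v$ under the measure proportional to $\nu/\psi_a$. The message $\mu_{a\to v}$ is its law under the measure proportional to $\nu/(p(\sigma_v)\prod_{b\in\partial v\setminus a}\psi_b)$. The messages predict that the marginals of $\nu$ on $\nabla v$ and on $\partial a$ are
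\begin{equation}\label{eq:local}
\frac{p(\tau_v)}{z_v(S)}\prod_{a\in\partial v}\Big(\psi_a(\tau)\prod_{w\in\partial a\setminus v}\mu_{w\to a}(\tau_w)\Big)\qquad\text{and}\qquad\frac{\psi_a(\tau)}{y_a(S)}\prod_{w\in\partial a}\mu_{w\to a}(\tau_w),
\end{equation}
where $z_v(S)$ and $y_a(S)$ are the normalizing constants. The \emph{Bethe free energy} of $S$ is
\[\cB(G,S)=\sum_v\log z_v(S)-(k-1)\sum_a\log y_a(S).\]
The expected number of nodes on cycles of length at most four is bounded. We omit such nodes from all sums of this kind.

\begin{definition}[\cite{CP}]
The set $S$ is an \emph{$\eps$-Bethe state} if the following two conditions hold.
\begin{description}
\item[BS1] The Belief Propagation equations
\[\mu_{v\to a}(\chi)\propto p(\chi)\prod_{b\in\partial v\setminus a}\mu_{b\to v}(\chi),\qquad\mu_{a\to v}(\chi)\propto\sum_{\tau:\tau_v=\chi}\psi_a(\tau)\prod_{w\in\partial a\setminus v}\mu_{w\to a}(\tau_w)\]
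hold up to errors in total variation that sum to at most $\eps n$.
\item[BS2] Choose up to $1/\eps$ variables $v$ and up to $1/\eps$ constraints $a$ at random. The joint law under $\nu$ of the spins on the sets $\nabla v$ and $\partial a$ is within expected total variation distance $\eps$ of the product of the laws~\eqref{eq:local}.
\end{description}
\end{definition}

The main theorem of~\cite{CP}, Theorem~2.5 there, provides a decomposition into Bethe states. It does not relate the weight of a state to its messages. Parts (i) and (ii) below do so.

\begin{theorem}\label{thm:bethe}
For every $L=L(n)\to\infty$ there is $\eps=\eps(n)\to0$ such that the following holds with high probability. There is a partition $S_0,S_1,\dots,S_\ell$ of $\Omega^n$ with $\ell\leq L$ and $\mu_G(S_0)\leq\eps$, in which $S_1,\dots,S_\ell$ are $\eps$-Bethe states of mass at least $1/n$, and:
\begin{enumerate}[(i)]
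\item $\cB(G,S_i)\geq\log Z(G)-\eps n$ for all $i\in[\ell]$;
\item if {\bf POS} holds and $n\in\cN$, then also $\cB(G,S_i)\leq\log Z(G)+\eps n$ for all $i\in[\ell]$.
\end{enumerate}
Here $\cN$ is a deterministic set of density one among the admissible integers.
\end{theorem}

Thus, in case (ii), each state contributes $Z(G)\mu_G(S_i)=\exp(\cB(G,S_i)+o(n))$ to the partition function. The free energy can be read off any single state, at every temperature. By comparison, \cite[Theorem~2.6]{CP} involves all the states, a random reweighting and an iterated $\liminf$.

\subsection{The variational formula}
With independent copies $\psi_1,\dots,\psi_d$ of $\psi$, define the \emph{vertex factor} on $\Omega^{d(k-1)}$ and the \emph{edge factor} on $\Omega^k$ by
\[z(\sigma)=\sum_{\chi\in\Omega}p(\chi)\prod_{j=1}^d\psi_j(\chi,\sigma_{j,2},\dots,\sigma_{j,k}),\qquad y=\psi.\]
The M\'ezard--Parisi functional of a trial is $\cP(\zeta,m)=\E\val z_{\zeta,m}-\kappa\,\E\val y_{\zeta,m}$. Let $\cP_r$ be its minimum over $\zeta\in\cX_{r+1}$ at the equally spaced exponents. The minimum is attained, by continuity and compactness.

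\begin{theorem}\label{thm:MP}
There is a constant $C$, depending only on $d$, $k$ and $\E e^{3B}$, such that
\[\liminf_{n\to\infty}F_n\geq\cP_r-C/r^2\qquad\text{for all }r\geq1.\]
If {\bf POS} holds, then $F=\lim F_n$ exists and $F\leq\cP_r\leq F+C/r^2$ for all $r$. In particular $F=\inf_r\cP_r$.
\end{theorem}

Both theorems remain true if $G$ is conditioned on being simple; see Section~\ref{sec:basics}.

\subsection{Discussion and related work}
\subsubsection*{The free energy}
The upper bound in Theorem~\ref{thm:MP} goes back to the interpolation method of Franz and Leone~\cite{FL} and Panchenko and Talagrand~\cite{PT}. Versions for prescribed degrees appear in~\cite{CP,LO}. The new part is the lower bound, together with the rate. It replaces the invariant kernels of \cite[Theorem~2.7]{CP}, which follow Panchenko~\cite{P0}, by an explicit finite hierarchy.

The closest results are those of~\cite{OAI,P1,P2}. They concern Poisson degrees and are stated without a rate. Panchenko works with ultrametricity and hierarchical exchangeability. OpenAI builds a finite auxiliary hierarchy, perturbs it by random marks, and proves that multi-overlaps concentrate by expanding over trees. From~\cite{OAI} we take the auxiliary hierarchy, the marks, and the use of a bound on martingale increments. Our proof then takes a different route. It adds one level at a time, on widely separated scales. Each level is made to factorize by a variant of the pinning lemma~\cite{CKPZ,Mon,RT}, so no tree expansion or Ghirlanda--Guerra identity is needed. As in all these works, the starting point is the scheme of Aizenman, Sims and Starr~\cite{ASS}.

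\subsubsection*{The weights of the states}
The identity $\log Z=\cB+o(n)$ was known under a replica symmetry assumption~\cite{CPRS}. Theorem~\ref{thm:bethe} is a diluted counterpart of the TAP representation of mean-field spin glasses~\cite{CPS}. Part (i) applies the entropy inequality for random regular graphs (see~\cite{BS}) to many replicas at once, in the spirit of~\cite{CPS}. Part (ii) differentiates the interpolation bound in a Parisi parameter at the value one.

\subsubsection*{What remains open}
Some hypothesis like {\bf POS} is needed for $F=\inf_r\cP_r$. Take $k=2$, $d=4$, $\Omega=\{\pm1\}$, uniform $p$ and the ferromagnetic weight $\psi=e^{-\beta\one\{\sigma_1\neq\sigma_2\}}$. Then $F_n\geq-\log2$. The depth-one trial that is uniform on the two point masses gives $\cP_1\leq-\frac54\beta+\beta$, which is smaller for large $\beta$.

On the other hand, we expect Theorem~\ref{thm:bethe}(ii) to hold for all models and all $n$, and we have not proved this. By~\eqref{eq:key} below, under {\bf POS} the exceptional sizes would disappear if the differences $\E\log Z(G(n+k))-\E\log Z(G(n))$ were known to converge. We also do not prove that $F_n$ converges without {\bf POS}.

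\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}\label{sec:basics}
Let $B_a=-\log\min\psi_a$ and $B_v=\sum_{a\in\partial v}B_a$. Adding, deleting or reattaching a constraint $a$ changes $\log Z$ by at most $B_a$. The usual martingale argument therefore gives $\Var\log Z(G)=O(n)$. So conditioning on an event of probability $\Omega(1)$, such as simplicity, changes $\E\log Z(G)$ by $O(\sqrt n)$. It also preserves statements that hold with high probability.

Let $G(n,c)$ be the factor graph with only $dn/k-c$ constraints, whose clones are mapped to variable clones by a uniformly random injection. It has $kc$ \emph{free} variable clones. Fix $c\geq0$ and a multiple $M$ of $k$, and let $\Gamma=G(n,c+\kappa M)$. Attaching $\kappa M$ new constraints to distinct random free clones of $\Gamma$ produces $G(n,c)$. Alternatively, we can add $M$ new variables, each with $d$ new constraints whose other clones are attached to distinct random free clones. Call the result $G^+$.

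\begin{lemma}\label{lem:add}
Up to relabelling, $G^+$ with its new variables marked is within total variation distance $O(1/n)$ of $G(n+M,c)$ with $M$ independent random variables marked. Moreover, $\E\log Z(G^+)=\E\log Z(G(n+M,c))+O(1/n)$.
\end{lemma}
\begin{proof}
With probability $1-O(1/n)$ the clones of the last $M$ variables of $G(n+M,c)$ are matched to $dM$ distinct constraints. Given this event, the graph is distributed as $G^+$. Any two conditionings on the partners of these $dM$ clones can be coupled by reattaching $O(M)$ constraints. Hence the corresponding conditional expectations of $\log Z$ differ by $O(1)$.
\end{proof}

\subsection{Nested averages}\label{sec:nested}
Consider a probability space $(\Sigma,w)$ with $\sigma$-algebras $\cF_0\supseteq\dots\supseteq\cF_h$, where $\cF_h$ is trivial, and exponents $1\geq m_1\geq\dots\geq m_h\geq0$. We write $w[\,\cdot\,]$ for expectation under $w$. For a bounded $\cF_0$-measurable $X$ let
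\[X_0=X,\qquad X_i=\frac1{m_i}\log w\big[e^{m_iX_{i-1}}\mid\cF_i\big],\qquad\Phi(X)=X_h.\]
For $m_i=0$ this means $X_i=w[X_{i-1}\mid\cF_i]$. The \emph{tilt} $w^X$ is the measure with density $\exp(\sum_im_i(X_{i-1}-X_i))$. We write $\Phi^X$ for the nested average under $w^X$, and $\osc X=\sup X-\inf X$.

\begin{fact}\label{fact:nested}
\begin{enumerate}[(i)]
\item $\Phi$ is monotone and commutes with adding constants.
\item If $m_i=m_{i+1}$, then $\cF_i$ can be dropped without changing $\Phi$ or $w^X$.
\item $\Phi(X+X')=\Phi(X)+\Phi^X(X')$ and $(w^X)^{X'}=w^{X+X'}$.
\item The density of $w^X$ lies between $e^{-\osc X}$ and $e^{\osc X}$.
\end{enumerate}
\end{fact}
\begin{proof}
Parts (i) and (ii) are immediate. Given $\cF_i$, the tilt weighs $\cF_{i-1}$-measurable variables by $e^{m_i(X_{i-1}-X_i)}$. By induction, the $i$th nested value of $X'$ under $w^X$ is therefore $(X+X')_i-X_i$, which gives (iii). With $m_{h+1}=0$, the logarithm of the density equals $\sum_{i\geq1}(m_i-m_{i+1})(X_0-X_i)$, which gives (iv).
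\end{proof}

The next bounds do not depend on the number $h$ of levels.

\begin{lemma}\label{lem:exponents}
Let $m$ and $m+\delta$ be two sequences of exponents, $\Delta=\max_i|\delta_i|$ and $b=\osc X$. Let $\Phi_t$ be the nested average of $X$ with exponents $m+t\delta$. There is an absolute constant $C_0$ such that for $t\in[0,1]$,
\[|\partial_t\Phi_t|\leq C_0e^{3b}\Delta,\qquad|\partial_t^2\Phi_t|\leq C_0e^{3b}\Delta^2.\]
\end{lemma}
\begin{proof}
Assume $0\leq X\leq b$. Fix $t$ and write $m_i$ for the current exponents. Let $\E_i$, $\Var_i$, $\Cov_i$ refer to $w^X$ given $\cF_i$, and put $v_i=\Var_iX_{i-1}$.

With $K(m)=\log w[e^{mX_{i-1}}\mid\cF_i]$ we have $X_i=\int_0^1K'(um_i)\dd u$. Hence $0\leq X_i\leq K'(m_i)=\E_iX_{i-1}$, and so $v_i\leq\E_iX_{i-1}^2-X_i^2$. Telescoping gives
\begin{equation}\label{eq:energy}
\sum_{l\leq i}\E_iv_l\leq b^2.
\end{equation}
For $m\in[0,1]$, $K''(m)$ is the variance of $X_{i-1}$ under a measure whose density relative to $\E_i$ is at most $e^b$. Also $|K'''|\leq bK''$. So the first two partial derivatives $a_i,a_i'$ of $X_i$ with respect to $m_i$ satisfy $0\leq a_i\leq e^bv_i$ and $|a_i'|\leq be^bv_i$.

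Denoting $t$-derivatives by dots, we have $\dot X_0=\ddot X_0=0$ and
\begin{align*}
\dot X_i&=\E_i\dot X_{i-1}+\delta_ia_i,\\
\ddot X_i&=\E_i\ddot X_{i-1}+m_i\Var_i\dot X_{i-1}+2\delta_i\Cov_i(X_{i-1},\dot X_{i-1})+\delta_i^2a_i'.
\end{align*}
By~\eqref{eq:energy}, $|\dot X_i|\leq Q:=\Delta b^2e^b$, which is the first claim. Further,
\[\Var_i\dot X_{i-1}=\E_i\dot X_{i-1}^2-(\dot X_i-\delta_ia_i)^2\leq\E_i\dot X_{i-1}^2-\dot X_i^2+2Q\Delta a_i.\]
Therefore $\sum_i\E_h\Var_i\dot X_{i-1}\leq2Q^2$. Summing the recursion for $\ddot X_i$ and applying Cauchy--Schwarz, we obtain $|\ddot X_h|\leq2Q^2+3\Delta bQ+\Delta^2b^3e^b$.
\end{proof}

\section{Bethe state decompositions}\label{sec:states}

\subsection{The construction}
We decompose $\Omega^n$ by pinning, as in~\cite{CP}. Put $D=d(k-1)$. Let $\Theta=\Theta(n)\to\infty$ satisfy $\Theta\leq\log\log n$ and $|\Omega|^{(D+1)\Theta}\leq L$. Choose $\theta\in\{0,\dots,\Theta-1\}$ uniformly, and independent random variable nodes $u_1,\dots,u_\theta$, the \emph{pins}. The values of the spins on $W=\bigcup_j\nabla u_j$ partition $\Omega^n$ into at most $L$ subcubes.

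Let $S$ be a subcube drawn according to $\mu_G$, and let $\nu=\mu_G(\,\cdot\mid S)$. In this section, error terms $o(\,\cdot\,)$ are meant in probability over $G$, the pins, $S$ and any further random nodes. Spins are \emph{nearly independent} if their joint law is within $o(1)$ of a product in total variation.

\begin{lemma}[Pinning lemma~\cite{CKPZ,Mon,RT}]\label{lem:pin}
For fixed $j$ and independent random variable nodes $v_1,\dots,v_j$, the vectors $\sigma_{\nabla v_1},\dots,\sigma_{\nabla v_j}$ are nearly independent under $\nu$.
\end{lemma}
\begin{proof}
Let $H_t$ be the expected conditional entropy of $\sigma_{\nabla v_1}$ given the neighborhoods of $t$ pins. It decreases in $t$ and is at most $(D+1)\log|\Omega|$. The expected relative entropy of the joint law from the product of its marginals is $\sum_{i<j}(H_\theta-H_{\theta+i})$. Its mean over $\theta$ is $O(j^2/\Theta)$. Now apply Pinsker's inequality.
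\end{proof}

A random constraint is adjacent to a uniformly random variable, so the lemma also covers the sets $\partial a$ of random constraints. The next statement is essentially \cite[Theorem~2.5]{CP}. We give a short proof that only needs~\eqref{eq:moment}.

\begin{proposition}\label{prop:state}
For every fixed $\eps>0$, $S$ is an $\eps$-Bethe state with probability $1-o(1)$.
\end{proposition}
\begin{proof}
Choose a variable $v$ and constraints $a_1,\dots,a_D$ at random. Let $G-v$ be $G$ without $v$ and $\partial v$, and obtain $H$ from $G-v$ by deleting $a_1,\dots,a_D$. With high probability the deleted constraints are distinct, their neighbors other than $v$ are all distinct, and none of their neighbors is a pin. We work on this event.

Passing from $\nu$ to $\mu_H(\,\cdot\mid S)$ reweights the spins on $\nabla v,\partial a_1,\dots,\partial a_D$ by separate factors, each bounded in probability. So Lemma~\ref{lem:pin} has two consequences.
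\begin{enumerate}[(a)]
\item Under $\mu_H(\,\cdot\mid S)$ the first neighbors of $a_1,\dots,a_D$ are nearly independent.
\item The laws of $\sigma_{\nabla v\setminus v}$ under $\mu_H(\,\cdot\mid S)$ and $\mu_{G-v}(\,\cdot\mid S)$ differ by $o(1)$.
\end{enumerate}
Now exchange the partners of the $D$ clones of $\partial v$ that lead away from $v$ with the partners of the first clones of $a_1,\dots,a_D$. This involution preserves the law of the graph and leaves $H$ and $W$ unchanged. It changes the probability of each subcube by a factor of at most $\exp(2B_v+2\sum_iB_{a_i})$. Hence (a) also holds for the $D$ variables in $\nabla v\setminus v$. By (b), these variables are nearly independent under $\mu_{G-v}(\,\cdot\mid S)$.

The marginal of $\nu$ on $\nabla v$ is proportional to $p(\tau_v)\prod_{a\in\partial v}\psi_a(\tau)$ times their joint law. Up to $o(1)$, it is therefore the Boltzmann distribution of a tree with independent priors at the leaves. On such a tree the message from a leaf equals its prior, and both~\eqref{eq:local} and the equations in {\bf BS1} are exact at $v$ and $\partial v$. The messages involved are functions of the marginal on $\nabla v$, and they are uniformly continuous when $B_v$ is bounded. Thus these identities hold in $G$ up to $o(1)$. Together with Lemma~\ref{lem:pin}, this proves {\bf BS1} and {\bf BS2}.
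\end{proof}

\subsection{The entropy bound}

\begin{proposition}\label{prop:entropy}
For every model, $\log Z(G)\leq\cB(G,S)+o(n)$.
\end{proposition}
\begin{proof}
Write $H(\,\cdot\,)$ for entropy. We first show that
\begin{equation}\label{eq:entropy}
H(\nu)\leq\sum_aH(\nu_{\partial a})-(d-1)\sum_vH(\nu_v)+o(n).
\end{equation}
Fix $r$ and consider colorings of the variables by $\Omega^r$. A coloring has an empirical distribution $\pi$ of colors at the variables and an empirical distribution $\hat\pi$ of $k$-tuples of colors at the constraints. There are at most $e^{nH(\pi)}$ colorings with a given $\pi$. For each of them the random matching arranges the $dn$ colored clones uniformly, so it produces $\hat\pi$ with probability at most $n^{O(1)}\exp(\frac{dn}kH(\hat\pi)-dnH(\pi))$. There are only polynomially many pairs $(\pi,\hat\pi)$. By Markov's inequality, with high probability each pair is realized by at most
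\[n^{O(1)}\exp\Big(\frac{dn}kH(\hat\pi)-(d-1)nH(\pi)\Big)\]
colorings.

Now let the coloring consist of $r$ independent samples from $\nu$. By Lemma~\ref{lem:pin} and Chebyshev's inequality, with probability $1-o(1)$ the distributions $\pi$ and $\hat\pi$ are within $o(1)$ of their means $\pi^*$ and $\hat\pi^*$. These means are the averages of $\nu_v^{\otimes r}$ over $v$ and of $\nu_{\partial a}^{\otimes r}$ over $a$. Hence
\[rH(\nu)\leq\frac{dn}kH(\hat\pi^*)-(d-1)nH(\pi^*)+o(n).\]
By concavity, $nH(\pi^*)\geq r\sum_vH(\nu_v)$. The $r$ samples on $\partial a$ carry information about a random $a$ only through their empirical distribution, which takes at most $(r+1)^{|\Omega|^k}$ values. So $H(\hat\pi^*)$ exceeds the average of $rH(\nu_{\partial a})$ by at most $|\Omega|^k\log(r+1)$. Dividing by $r$ and letting $r\to\infty$ proves~\eqref{eq:entropy}.

Let $\mathcal E=\nu[\sum_v\log p(\sigma_v)+\sum_a\log\psi_a]$. There are $n^{o(1)}$ subcubes, so $\mu_G(S)\geq1/n$ with probability $1-o(1)$. Therefore
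\[\log Z(G)=\log(Z(G)\mu_G(S))+o(n)=H(\nu)+\mathcal E+o(n).\]
It remains to identify $\mathcal E$ plus the right side of~\eqref{eq:entropy} with $\cB(G,S)+o(n)$. If the marginals of $\nu$ were exactly~\eqref{eq:local}, taking logarithms and averaging would give
\begin{align*}
\log z_v(S)&=H(\nu_{\nabla v})+\nu\Big[\log p(\sigma_v)+\sum_{a\in\partial v}\Big(\log\psi_a+\sum_{w\in\partial a\setminus v}\log\mu_{w\to a}(\sigma_w)\Big)\Big],\\
\log y_a(S)&=H(\nu_{\partial a})+\nu\Big[\log\psi_a+\sum_{w\in\partial a}\log\mu_{w\to a}(\sigma_w)\Big],\\
H(\nu_{\nabla v})&=\sum_{a\in\partial v}H(\nu_{\partial a})-(d-1)H(\nu_v).
\end{align*}
The last line expresses conditional independence given $\sigma_v$. Substituting into $\cB(G,S)$, the messages cancel and the desired identity follows.

By Proposition~\ref{prop:state}, \eqref{eq:local} holds up to $o(1)$ at a random node. Each message $\mu_{w\to a}$ is a point mass if $w\in W$, and is bounded below by $e^{-B_w}\min p$ otherwise. So the three identities hold up to errors that sum to $o(n)$.
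\end{proof}

\section{The free energy: upper bound}\label{sec:upper}

\subsection{Outline}
Let $(\Sigma,w)$ be a standard probability space. Let $V$ be a set of $d(k-1)n$ \emph{sites}, each with a measurable map $s\mapsto\mu_{s,x}\in\cX_1$ on $\Sigma$. A factor $f$ whose inputs are attached to sites $x_1,x_2,\dots$ defines a function $f(s)=\sum_\tau f(\tau)\prod_i\mu_{s,x_i}(\tau_i)$. Take $n$ independent vertex factors $z_i$ and $\kappa n$ independent edge factors $y_j$. Attach the inputs of each family to $V$ by a uniformly random bijection.

\begin{proposition}\label{prop:interp}
Assume {\bf POS}. There is a sequence $\eta_n\to0$, depending only on the model, such that
\[nF_n\leq\E\log w\Big[\prod_{i\leq n}z_i\Big]-\E\log w\Big[\prod_{j\leq\kappa n}y_j\Big]+\eta_nn.\]
\end{proposition}

This is \cite[Proposition~5.2]{CP}, except that the sites are sampled without replacement. We need this version in Section~\ref{sec:weights}, so we prove it below.

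We also use the basic property of Ruelle cascades \cite[Theorem~2.9]{Pbook}. For $0<t_1<\dots<t_h<1$ there are random probability weights $(v_\alpha)$ on the leaves of the tree $\mathbb N^h$ with the following property. Attach independent variables to the non-root vertices, with a law depending only on the depth and independent of the weights. Let $X_\alpha$ be a fixed bounded function of the variables on the path to $\alpha$. Then
\begin{equation}\label{eq:RPC}
\E\log\sum_\alpha v_\alpha e^{X_\alpha}=\text{the nested average of $X_\alpha$, with exponent $t_i$ for the variable at depth $i$}.
\end{equation}

\begin{corollary}\label{cor:upper}
Assume {\bf POS}. Then $\limsup F_n\leq\cP_r$ for all $r$.
\end{corollary}
\begin{proof}
Let $\zeta\in\cX_{r+1}$ and take the cascade with parameters $1/r,\dots,(r-1)/r$ as $(\Sigma,w)$. For each site independently, label the root by a sample from $\zeta$, and label every other vertex by an independent sample from the label of its parent. The leaves then carry elements of $\cX_1$, which serve as the $\mu_{s,x}$. Apply Proposition~\ref{prop:interp} given the weights and labels, average, and use~\eqref{eq:RPC}. The value~\eqref{eq:val} is additive over factors with disjoint inputs, so we obtain $F_n\leq\cP(\zeta,m)+\eta_n$.
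\end{proof}

\subsection{Proof of Proposition~\ref{prop:interp}}
We use three kinds of constraints, each with its own copy of $\psi$:
\begin{itemize}
\item the first kind has all $k$ inputs attached to variable clones;
\item the second kind has one input attached to a variable clone and $k-1$ to sites;
\item the third kind has all $k$ inputs attached to sites.
\end{itemize}
Attach $a$, $b$ and $c$ constraints of these kinds by uniformly random injections. Let $\Psi(a,b,c)$ be the expected logarithm of the resulting partition function on $\Sigma\times\Omega^n$, with prior $w\otimes p^{\otimes n}$. Put $\Psi=0$ if there are not enough clones or sites. With $m=dn/k$, the claim reads
\[\Psi(m,0,(k-1)m)\leq\Psi(0,km,0)+o(n).\]

Fix $\eps>0$. For $t\in[0,1]$ let $a,b,c$ be independent Poisson variables whose means are $(1-\eps)m$ times $1-t$, $kt$ and $(k-1)(1-t)$, respectively. Writing $\Delta_1,\Delta_2,\Delta_3$ for the forward differences of $\Psi$ in its three arguments, we have
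\[\partial_t\E\Psi(a,b,c)=-(1-\eps)m\,\E[\Delta_1-k\Delta_2+(k-1)\Delta_3].\]
In expectation a fraction $\eps$ of the clones and of the sites is unused. With probability $1-e^{-\Omega(n)}$ the unused fractions are at least $\eps/2$.

On this event, $\Delta_i$ is the expected logarithm of the Boltzmann average of one new constraint. At a cost of $O(1/(\eps n))$ we may sample its inputs with replacement. Parametrize the Boltzmann distribution on $\Sigma\times\Omega^n$ by $s\in[0,1]$, and the unused clones and the unused sites by $x\in[0,1]$. The point masses at the spins of the unused clones form a kernel $\mu$, and the unused sites form a kernel $\mu'$. In the notation of {\bf POS}, the three Boltzmann averages are $1-u_k$, $1-u_1$ and $1-u_0$.

Expanding $\log(1-u)=-\sum_\ell u^\ell/\ell$ and applying {\bf POS} to each term gives $\Delta_1-k\Delta_2+(k-1)\Delta_3\leq O(1/(\eps n))$. Hence $\E\Psi$ at $t=0$ exceeds $\E\Psi$ at $t=1$ by at most $O_\eps(1)$.

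Each additional constraint changes $\Psi$ by at most $\E B$. So the values at $t=0$ and $t=1$ are within $O(\eps n+\sqrt n)$ of the two sides of the claim. None of the error terms depends on $w$ or on the $\mu_{s,x}$, and $\eps$ was arbitrary.\qed

\section{The free energy: lower bound}\label{sec:lower}

\subsection{Outline}
Let $F_-=\liminf F_n$. We do not use {\bf POS} until Section~\ref{sec:weights}. Let $f^+$ be a product of $k$ independent vertex factors and $f^-$ a product of $d(k-1)$ independent edge factors, each on disjoint inputs. Both have $D'=kd(k-1)$ inputs. By additivity,
\begin{equation}\label{eq:macro}
\E\val{f^+}_{\zeta,m}-\E\val{f^-}_{\zeta,m}=k\cP(\zeta,m).
\end{equation}

A \emph{system} $\cS$ is a finite probability space $(\Sigma,w)$ with $\sigma$-algebras and exponents as in Section~\ref{sec:nested}, together with a finite set $V$ of sites and $\Omega$-valued random variables $(\sigma_x)_{x\in V}$. Let $X^{a,b}$ be the sum of $a$ independent copies of $\log f^+$ and $b$ independent copies of $\log f^-$, with every input evaluated at $\sigma_x$ for an independent uniform $x\in V$. Define
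\[\Delta_T(\cS)=\frac1T\,\E\big[\Phi(X^{T,0})-\Phi(X^{0,T})\big].\]
This number is bounded in absolute value by a constant of the model. Write $\cS^X$ for the system with $w$ replaced by $w^X$. Fact~\ref{fact:nested} gives
\begin{equation}\label{eq:cheap}
|\Delta_T(\cS^X)-\Delta_T(\cS)|\leq2\osc(X)/T.
\end{equation}
Moreover, if $J$ is uniform on $\{0,\dots,K-1\}$ and $X=X^{JT,(K-1-J)T}$, then
\begin{equation}\label{eq:telescope}
\E\Delta_T(\cS^X)=\Delta_{KT}(\cS).
\end{equation}
Indeed, given $J$, the left side equals $T^{-1}\E[\Phi(X^{(J+1)T,(K-1-J)T})-\Phi(X^{JT,(K-J)T})]$ by Fact~\ref{fact:nested}(iii). These terms telescope in $J$.

Our goal is a system with $\Delta_1$ at most about $kF_-$ in which different sites evolve independently at every level. Fix $N\geq2$ and put $\lambda_i=1-i/N$. For $0\leq j<N$, a \emph{system of stage $j$} has the $\sigma$-algebras
\[\cA_0\supseteq\cC_1\supseteq\cA_1\supseteq\dots\supseteq\cC_j\supseteq\cA_j\supseteq\{\emptyset,\Sigma\},\]
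with $\cA_0$ the power set. The step to $\cC_i$ has exponent $\lambda_{i-1}$, the step to $\cA_i$ has exponent $\lambda_i$, and the last step has exponent $\lambda_j$. In addition, the system carries $\cA_i$-measurable variables $Y_i^x\in\cX_i$ for $i\leq j$ and $x\in V$, where $Y_0^x=\sigma_x$.

We want the $Y_{i-1}^x$ to behave, given $\cA_i$, like independent samples from the $Y_i^x$. To measure this, let $\varphi:\cX_{i-1}\to[-1,1]$ be continuous and put
\[\xi_x=\varphi(Y_{i-1}^x)-\int\varphi\dd Y_i^x,\qquad R_{i,\varphi}=\frac1{|V|}\sum_{x\in V}\xi_x(s)\xi_x(s').\]
Here $s$ has law $w$, and $s'$ is a conditionally independent copy of $s$ given $\cA_i$. For each $i$ fix a dense sequence $(\varphi_{i,l})_{l\geq1}$ of such functions, and let
\[\rho(\cS)=\sum_{i=1}^j\sum_{l\geq1}2^{-l}\,w\big[|R_{i,\varphi_{i,l}}|\big].\]
Tilting leaves the functions $Y_i^x$ unchanged. By Fact~\ref{fact:nested}(iv), it multiplies the law of $(s,s')$ by at most $e^{3\osc X}$. Hence
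\begin{equation}\label{eq:robust}
\rho(\cS^X)\leq e^{3\osc X}\rho(\cS).
\end{equation}

\begin{proposition}\label{prop:stage}
For all $0\leq j<N$, $T\geq1$ and $\eta>0$ there is a system of stage $j$ with $\Delta_T\leq kF_-+\eta$ and $\rho\leq\eta$.
\end{proposition}

\begin{proposition}\label{prop:trial}
For every $\eps>0$ there is a trial with $\cP(\zeta,m)\leq F_-+\eps$.
\end{proposition}

We prove these in Sections~\ref{sec:stage} and~\ref{sec:trial}. Section~\ref{sec:round} then reduces the number of levels.

\subsection{Proof of Proposition~\ref{prop:stage}}\label{sec:stage}
We use induction on $j$.

\subsubsection*{Stage zero}
Here $\rho=0$. Let $M=kT$, let $c$ be a large constant, and let $\Gamma=G(n,c+\kappa M)$. Take $w=\mu_\Gamma$, let $V$ be the set of free clones, and let $\sigma_x$ be the spin of the variable that owns $x$.

If the sites were sampled without replacement, $\Phi(X^{T,0})$ and $\Phi(X^{0,T})$ would be the changes in $\log Z$ upon passing from $\Gamma$ to $G^+$ and to $G(n,c)$. Sampling with replacement costs $O_T(1/c)$. So Lemma~\ref{lem:add} gives
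\[\E\Delta_T=\frac1T\big(\E\log Z(G(n+kT,c))-\E\log Z(G(n,c))\big)+O_T(1/c)+o(1).\]
Since $\E\log Z(G(n,c))=nF_n+O(c)$, telescoping shows that the $\liminf$ of the first term is at most $kF_-$. Choose $c$, then $n$, and then a realization of $\Gamma$ with $\Delta_T\leq\E\Delta_T$.

\subsubsection*{Adding a level}
Suppose that the claim holds for some $j\leq N-2$. Put $\lambda=\lambda_j$ and $\lambda'=\lambda_{j+1}\geq1/N$. Given $T$ and $\eta$, we will choose large integers $M$, $\Theta$, $K$ and then a small $\eta'>0$, in this order. Let $\eps=\Theta^{-1/4}$. Take a system of stage $j$ with $\Delta_{KT}\leq kF_-+\eta'$ and $\rho\leq\eta'$.

Enlarge $\Sigma$ by independent uniform \emph{marks} $\gamma_1,\dots,\gamma_\Theta\in\{\pm1\}$, and include the marks in $\cA_0,\cC_1,\dots,\cA_j$. Choose $\theta\in\{0,\dots,\Theta-1\}$ uniformly, and append
\[\cC=\cC_{j+1}=\sigma(\gamma_1,\dots,\gamma_\Theta),\qquad\cA=\cA_{j+1}=\sigma(\gamma_1,\dots,\gamma_\theta),\]
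with the exponents required at stage $j+1$. This changes neither $\Delta_{KT}$ nor the terms of $\rho$ with $i\leq j$.

Next choose $x_1,\dots,x_\Theta\in V$ and $l_1,\dots,l_\Theta\in[M]$ independently and uniformly. Tilt the system by
\[X=\eps\sum_{t=1}^\Theta\gamma_t\,\varphi_{j+1,l_t}(Y_j^{x_t})+X^{JT,(K-1-J)T},\]
with $J$ as in~\eqref{eq:telescope}. Call the resulting measure $\tilde w$. By Fact~\ref{fact:nested}(ii), it does not depend on $\theta$. Let $Y_{j+1}^x$ be the conditional law of $Y_j^x$ given $\cA$ under $\tilde w$. This defines a random system $\tilde\cS$ of stage $j+1$. By~\eqref{eq:cheap} and~\eqref{eq:telescope},
\begin{equation}\label{eq:newDelta}
\E\Delta_T(\tilde\cS)\leq kF_-+\eta'+\frac{4\eps\Theta}{KT}.
\end{equation}

The marks act as weak observations of the $Y_j^x$. The following lemma shows that they make the new level factorize. Its constant is absolute; in particular it does not depend on $K$ or on the old system.

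\begin{lemma}\label{lem:marks}
For $l\leq M$ and $\varphi=\varphi_{j+1,l}$ we have $\E\,\tilde w[R_{j+1,\varphi}^2]=O(MN^2\Theta^{-1/2})$.
\end{lemma}
\begin{proof}
Put $h^x=\varphi(Y_j^x)$. For fixed $x$, the conditional means $\tilde w[h^x\mid\gamma_1,\dots,\gamma_t]$ form a martingale in $t$ that is bounded by one. Its squared increments therefore have total mean at most one. With $\gamma=\gamma_{\theta+1}$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:mart}
\E\,\tilde w\big[\Cov_{\tilde w}(\gamma,h^x\mid\cA)^2\big]\leq1/\Theta.
\end{equation}

We compute this covariance to first order in $\eps$. Let $g=\varphi_{j+1,l_{\theta+1}}(Y_j^{x_{\theta+1}})$, and let $w^-$ be the tilt by $X-\eps\gamma g$. The measure $w^-$ does not depend on $(x_{\theta+1},l_{\theta+1})$. Under $w^-$, the mark $\gamma$ is uniform and independent of all other coordinates. Also, $\tilde w$ is the tilt of $w^-$ by $\eps\gamma g$.

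Put $\bar g=w^-[g\mid\cC]$, which does not depend on $\gamma$. The variable $\eps\gamma g$ is $\cA_j$-measurable. Its nested value at $\cC$ is $\eps\gamma\bar g+O(\eps^2)$. Its final nested value is $O(\eps^2)$, because $\gamma$ has mean zero. Hence, uniformly,
\[\frac{\mathrm d\tilde w}{\mathrm dw^-}=1+\eps\gamma\big(\lambda(g-\bar g)+\lambda'\bar g\big)+O(\eps^2).\]
In particular, on the coordinates other than $\gamma$, the measures $\tilde w$ and $w^-$ agree up to a factor $1+O(\eps^2)$.

Define the $\cA$-measurable positive semidefinite matrices
\[Q(x,x')=\Cov_{w^-}(h^x,h^{x'}\mid\cA),\qquad Q'(x,x')=w^-\big[\Cov_{w^-}(h^x,h^{x'}\mid\cC)\mid\cA\big].\]
Suppose that $l_{\theta+1}=l$, and write $x'=x_{\theta+1}$. Then $g=h^{x'}$, and the formula for the density gives
\[\Cov_{\tilde w}(\gamma,h^x\mid\cA)=\eps\big(\lambda Q'+\lambda'(Q-Q')\big)(x,x')+O(\eps^2).\]
The event $l_{\theta+1}=l$ has probability $1/M$. Both this event and the uniform site $x'$ are independent of $w^-$. Write $\|A\|^2=|V|^{-2}\sum_{x,x'}A(x,x')^2$. Averaging~\eqref{eq:mart} over $x$, we obtain
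\[\E\,w^-\big[\|\lambda'Q+(\lambda-\lambda')Q'\|^2\big]=O\big(M(\eps^{-2}\Theta^{-1}+\eps^2)\big)=O(M\Theta^{-1/2}).\]
Since $\operatorname{tr}(QQ')\geq0$, the squared norm on the left is at least $\|Q\|^2/N^2$.

Finally, the conditional mean of $R_{j+1,\varphi}^2$ given $\cA$ is the squared norm of the matrix $\Cov_{\tilde w}(h^x,h^{x'}\mid\cA)$. The entries of this matrix equal $Q(x,x')+O(\eps^2)$, and the lemma follows.
\end{proof}

We complete the induction. Lemma~\ref{lem:marks}, the bound $|R|\leq4$ and~\eqref{eq:robust} give
\[\E\rho(\tilde\cS)\leq O(N\sqrt M\,\Theta^{-1/4})+4\cdot2^{-M}+\eta'\,\E e^{3\osc X}.\]
By~\eqref{eq:moment}, $\E e^{3\osc X}$ is bounded in terms of $\Theta$, $K$ and $T$. Let $\eta_1>0$. Choosing $M$, $\Theta$, $K$ and $\eta'$ in turn, and recalling~\eqref{eq:newDelta}, we can ensure that
\[\E\rho(\tilde\cS)\leq\eta_1^2,\qquad\E\Delta_T(\tilde\cS)\leq kF_-+\eta_1.\]
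Some realization then satisfies $\Delta_T+\rho/\eta_1\leq kF_-+2\eta_1$. As $\Delta_T$ is bounded below, this realization has $\rho=O(\eta_1)$ and $\Delta_T\leq kF_-+2\eta_1$. Taking $\eta_1$ small finishes the proof.\qed

\subsection{Proof of Proposition~\ref{prop:trial}}\label{sec:trial}
Fix $N$. By Proposition~\ref{prop:stage} there is a sequence of systems of stage $N-1$ with $\Delta_1\leq kF_-+o(1)$ and $\rho=o(1)$.

For every $i$, raise the exponent of the step to $\cA_i$ from $\lambda_i$ to $\lambda_{i-1}$. Lower the exponent of the last step from $1/N$ to $0$. Keep $w$ unchanged. No exponent moves by more than $1/N$, so Lemma~\ref{lem:exponents} shows that $\Delta_1$ changes by $O(1/N)$. The $\cC_i$ can now be dropped, and the step from $\cA_{i-1}$ to $\cA_i$ has exponent $m_i=\lambda_{i-1}$.

Let $x_1,\dots,x_{D'}$ be independent uniform sites, and let $\mathbf Y_i=(Y_i^{x_1},\dots,Y_i^{x_{D'}})$. We claim that for every continuous $H:\cX_{i-1}^{D'}\to\mathbb R$,
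\begin{equation}\label{eq:product}
w[H(\mathbf Y_{i-1})\mid\cA_i]-\int H\dd\big(Y_i^{x_1}\otimes\dots\otimes Y_i^{x_{D'}}\big)\longrightarrow0\qquad\text{in }L^1.
\end{equation}
By the Stone--Weierstrass theorem we may assume that $H=\varphi_1\otimes\dots\otimes\varphi_{D'}$, with each $\varphi_t$ taken from the dense sequence. Write $\varphi_t(Y_{i-1}^{x_t})=\xi_t+\int\varphi_t\dd Y_i^{x_t}$ and expand the product. The difference in~\eqref{eq:product} becomes a bounded linear combination of the terms $w[\prod_{t\in I}\xi_t\mid\cA_i]$ with $I\neq\emptyset$. Averaged over the sites, such a term has mean square $w[\prod_{t\in I}R_{i,\varphi_t}]$. This tends to zero because $\rho\to0$, which proves the claim.

Fix $f:\Omega^{D'}\to(0,1]$, let $X=\log f(\mathbf Y_0)$, and let $U_i$ be as in~\eqref{eq:val}. Induction on $i$, using~\eqref{eq:product} with $H=e^{m_iU_{i-1}}$, shows that $X_i-U_i(\mathbf Y_i)\to0$ in $L^1$.

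Let $\zeta\in\cX_N$ be the empirical distribution of $(Y_{N-1}^x)_{x\in V}$, which is random under $w$. The last exponent is zero. Hence the average of $\Phi(X)$ over the sites equals $w[\val f_{\zeta,m}]+o(1)$. We apply this to $f^\pm$ and use dominated convergence and~\eqref{eq:macro} to get
\[k\,w[\cP(\zeta,m)]\leq kF_-+O(1/N)+o(1).\]
For large $N$, some value of $\zeta$ therefore has the required property.\qed

\subsection{Proof of Theorem~\ref{thm:MP}}\label{sec:round}
Take a trial $(\zeta,m)$, of depth $h$ say, from Proposition~\ref{prop:trial}. Consider the Markov chain in which $Y_h$ has law $\zeta$ and $Y_{i-1}$ has law $Y_i$. The value $\val f_{\zeta,m}$ is the nested average of $\log f$ over independent copies of this chain, one per input. Its exponents are $m_1,\dots,m_h$, followed by a final exponent $0$.

Let $U\in[0,1)$ be uniform and put $\hat m_i=\lfloor rm_i+U\rfloor/r$. This sequence is non-increasing, starts at $1$, and satisfies $|\hat m_i-m_i|\leq1/r$ and $\E\hat m_i=m_i$. Expand the nested averages of $\log z$ and $\log y$ to first order in $\hat m-m$. The linear terms have mean zero. By Lemma~\ref{lem:exponents}, the remainders contribute at most $C/r^2$ to the functional, where
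\[C=C_0\big((\E e^{3B})^d+\kappa\,\E e^{3B}\big).\]
So for some value of $U$, the functional with exponents $\hat m$ is at most $F_-+\eps+C/r^2$.

It remains to merge levels. For $0\leq l\leq r$ let $i(l)$ be the number of indices $i$ with $\hat m_i>1-l/r$, and let $\cG_l=\sigma(Y_i:i\geq i(l))$. Put $Y_0'=Y_0$, let $Y_l'$ be the conditional law of $Y_{l-1}'$ given $\cG_l$, and let $\zeta'\in\cX_{r+1}$ be the law of $Y_r'$. All steps between $\cG_{l-1}$ and $\cG_l$ have exponent $1-(l-1)/r$, and all later ones than $\cG_r$ have exponent $0$. By Fact~\ref{fact:nested}(ii) and the independence of the chains, the nested average of $\log f$ with exponents $\hat m$ equals $\val f_{\zeta'}$.

Thus $\cP_r\leq F_-+\eps+C/r^2$ for every $\eps>0$, which is the first assertion. Under {\bf POS}, Corollary~\ref{cor:upper} gives $\limsup F_n\leq\cP_r\leq F_-+C/r^2$ for all $r$, and the second assertion follows.\qed

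\subsection{Proof of Theorem~\ref{thm:bethe}}\label{sec:weights}
We use the subcubes of Section~\ref{sec:states}. Write $\av{\,\cdot\,}_G$ for the average over a subcube $S$ drawn from $\mu_G$. Assume {\bf POS} for now, and put
\[b_n=\frac1n\E\av{\cB(G,S)}_G,\qquad\delta_M(n)=\frac{(n+M)F_{n+M}-nF_n}M-F.\]

\begin{lemma}\label{lem:key}
There are a constant $C'$ and numbers $\eta_M'\to0$ such that for every fixed multiple $M$ of $k$ and every fixed $t\in(0,1)$,
\begin{equation}\label{eq:key}
t(b_n-F)\leq\delta_M(n)+\eta_M'+C't^2+o(1)\qquad(n\to\infty).
\end{equation}
\end{lemma}
\begin{proof}
Obtain $\Gamma=G(n,\kappa M)$ from $G$ by deleting $\kappa M$ random constraints, and obtain $G^+$ from $\Gamma$ as in Lemma~\ref{lem:add}. Define the subcubes using the pins in $\Gamma$. With high probability $W$ is the same in all three graphs. Also, up to $o(1)$ in total variation, the pins are uniform in $G^+$. So Lemma~\ref{lem:pin} applies to both $G$ and $G^+$.

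Let $Z_S$ be the mean, under $\mu_\Gamma(\,\cdot\mid S)$, of the product of the $M$ new vertex factors. Let $Y_S$ be the mean of the product of the $\kappa M$ deleted weight functions. Then
\begin{equation}\label{eq:ratios}
\mu_{G^+}(S)=\mu_\Gamma(S)Z_S\frac{Z(\Gamma)}{Z(G^+)},\qquad\mu_G(S)=\mu_\Gamma(S)Y_S\frac{Z(\Gamma)}{Z(G)}.
\end{equation}

\emph{Local quantities.} For $H\in\{\Gamma,G,G^+\}$ and a variable $v$ of $H$, let $\hat z_v(\sigma)$ be the $p$-average over the spin of $v$ of $\prod_{a\in\partial v}\psi_a(\sigma)$. Define
\[\ell_v(H,S)=-\log\mu_H[1/\hat z_v\mid S]\in[-B_v,0],\qquad\ell_a(H,S)=-\log\mu_H[1/\psi_a\mid S]\in[-B_a,0].\]
Let $h(H,S)$ be the average of $\ell_v(H,S)$ over all variables $v$. If~\eqref{eq:local} is exact, then $\ell_v=\log z_v(S)$ and $\ell_a=\log y_a(S)$. So Proposition~\ref{prop:state} yields
\begin{equation}\label{eq:bn}
b_n=\E\av{h(G,S)-\frac{k-1}n\sum_a\ell_a(G,S)}_G+o(1).
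\end{equation}

The measure $\mu_\Gamma(\,\cdot\mid S)$ arises from $\mu_{G^+}(\,\cdot\mid S)$ by reweighting with $\prod_{v\text{ new}}1/\hat z_v$. The mean of this weight is $1/Z_S$. Likewise, it arises from $\mu_G(\,\cdot\mid S)$ by reweighting with $\prod_{a\text{ deleted}}1/\psi_a$, whose mean is $1/Y_S$. The new and the deleted nodes are distributed like random nodes, by Lemma~\ref{lem:add} and by construction. By Lemma~\ref{lem:pin}, their neighborhoods and that of one more random variable are nearly independent. Hence, in probability,
\begin{align}
\log Z_S&=\sum_{v\text{ new}}\ell_v(G^+,S)+o(1),&h(\Gamma,S)&=h(G^+,S)+o(1)&&\text{for $S$ drawn from }\mu_{G^+},\label{eq:ZS}\\
\log Y_S&=\sum_{a\text{ deleted}}\ell_a(G,S)+o(1),&h(\Gamma,S)&=h(G,S)+o(1)&&\text{for $S$ drawn from }\mu_G.\label{eq:YS}
\end{align}
All these quantities are bounded by variables whose exponential moments are bounded uniformly in $n$. So the errors are negligible in the expectations below.

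\emph{Interpolation.} Let $\lambda=1-t$ and $\omega(S)=\mu_\Gamma(S)e^{tMh(\Gamma,S)}$. Take a one-level cascade $(v_\alpha)$ with parameter $\lambda$. Give each leaf $\alpha$ an independent subcube $S_\alpha$, drawn with probability proportional to $\omega$. Let $w$ assign the mass $v_\alpha\mu_\Gamma(\sigma\mid S_\alpha)$ to the pair $(\alpha,\sigma)$.

We apply Proposition~\ref{prop:interp} with $M$ in place of $n$. The sites are the $d(k-1)M$ free clones of $\Gamma$, and each carries the point mass at its spin. By~\eqref{eq:RPC},
\[\lambda M(F_M-\eta_M)\leq\E\log\sum_S\omega(S)Z_S^\lambda-\E\log\sum_S\omega(S)Y_S^\lambda.\]
By~\eqref{eq:ratios} and Lemma~\ref{lem:add}, the right side equals
\begin{equation}\label{eq:three}
M(F+\delta_M(n))+\E\log\av{e^{t(Mh(\Gamma,S)-\log Z_S)}}_{G^+}-\E\log\av{e^{t(Mh(\Gamma,S)-\log Y_S)}}_G+o(1).
\end{equation}

\emph{The two averages.} By Jensen's inequality, \eqref{eq:YS} and~\eqref{eq:bn},
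\[\E\log\av{e^{t(Mh(\Gamma,S)-\log Y_S)}}_G\geq tMb_n+o(1).\]
In the other average we substitute~\eqref{eq:ZS}. We then use Lemma~\ref{lem:add} to replace the new variables by $M$ independent random variables of $H=G(n+M)$. Jensen's inequality for this random choice gives the upper bound
\[\E\log\av{\Big(\frac1{n+M}\sum_ve^{t(h(H,S)-\ell_v(H,S))}\Big)^M}_H+o(1).\]
The exponents sum to zero over $v$. They are at most $t(B_v+\bar B)$ in absolute value, where $\bar B$ is the average of the $B_v$. So the inner average is at most $1+t^2A$, with $A$ the average of $(B_v+\bar B)^2e^{B_v+\bar B}$ over $v$. By~\eqref{eq:moment}, $\E A\leq C'$ for a constant $C'$. The last display is therefore at most $C't^2M+o(1)$.

Inserting both estimates into~\eqref{eq:three} and dividing by $M$ proves~\eqref{eq:key} with $\eta_M'=|\eta_M|+|F_M-F|$.
\end{proof}

We can now prove the theorem. For fixed $M$, the average of $\delta_M(n)$ over the admissible $n\leq N$ telescopes, and it tends to zero as $N\to\infty$. Average~\eqref{eq:key} over these $n$, and let $N\to\infty$, then $M\to\infty$, then $t\to0$. This shows that the Ces\`aro means of $b_n-F$ have non-positive $\limsup$.

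Proposition~\ref{prop:entropy} and uniform integrability give
\[\frac1n\E\av{|\cB(G,S)-\log Z(G)|}_G=b_n-F+o(1).\]
The left side is non-negative, and its Ces\`aro means tend to zero. Hence it tends to zero along a set $\cN$ of density one.

Now drop the assumption {\bf POS}. For each fixed $\eps$, Propositions~\ref{prop:state} and~\ref{prop:entropy} show that with probability $1-o(1)$ the random subcube $S$ is an $\eps$-Bethe state of mass at least $1/n$ that satisfies (i). Under {\bf POS} and for $n\in\cN$, it also satisfies (ii) with probability $1-o(1)$. The same remains true if $\eps=\eps(n)\to0$ slowly enough. By Markov's inequality, with high probability $G$ admits a choice of pins for which the offending subcubes have total mass at most $\eps$. Let $S_0$ be their union.\qed

\section{Applications}\label{sec:app}
In all our examples $k=2$, and {\bf POS} was checked in \cite[Section~7]{CP}. We recall the reason. Consider the matrix
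\[K_\ell(\sigma,\tau)=\E\prod_{j\leq\ell}(1-\psi(\sigma_j,\tau_j))\qquad(\sigma,\tau\in\Omega^\ell).\]
The quantity $\E[u_2^\ell+u_0^\ell-2u_1^\ell]$ is an average, over $s_1,\dots,s_\ell$, of the quadratic form of $K_\ell$ at the vector $\int_0^1(\bigotimes_j\mu_{s_j,x}-\bigotimes_j\mu'_{s_j,x})\dd x$. So {\bf POS} holds whenever all the $K_\ell$ are positive semidefinite.

\subsection{The spin glass}
Let $p$ be uniform on $\{\pm1\}$ and $\psi(\sigma,\tau)=(1+\tanh(\beta J)\sigma\tau)/2$. Since $B\leq\log2+2\beta|J|$, condition~\eqref{eq:moment} holds. Further,
\[K_\ell(\sigma,\tau)=2^{-\ell}\sum_{I\subset[\ell],\ |I|\text{ even}}\E[\tanh(\beta J)^{|I|}]\prod_{j\in I}\sigma_j\tau_j\]
is positive semidefinite. Passing to the normalization of Section~\ref{sec:sg} adds the same constant $\log2+\frac d2\E\log(2\cosh\beta J)$ to the free energy and to the functional. So Theorem~\ref{thm:sg} follows from Theorem~\ref{thm:MP}. Both parts of Theorem~\ref{thm:bethe} apply as well.

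\subsection{Independent sets and cuts}
For Corollary~\ref{cor:ground}(i) take $p(1)=e^\beta/(1+e^\beta)$ and $\psi=e^{-\beta\sigma\tau}$. Then $K_\ell$ is a positive multiple of $\prod_j\sigma_j\tau_j$, so {\bf POS} holds.

For a vertex set $A$ let $e(A)$ be the number of edges inside $A$. Deleting one endpoint of each such edge shows that $\max_A(|A|-e(A))=\alpha(\GG)$. Hence
\[e^{\beta\alpha(\GG)}\leq\sum_Ae^{\beta(|A|-e(A))}=(1+e^\beta)^nZ(\GG)\leq2^ne^{\beta\alpha(\GG)}.\]
By Theorem~\ref{thm:MP}, the expected logarithm of the middle term, divided by $n$, converges to $\phi_\beta=\inf_{r,\zeta}(\val z_\zeta-\frac d2\val y_\zeta)$, with $z$ and $y$ as in the corollary. So every limit point of $\E[\alpha(\GG)]/n$ lies in $[(\phi_\beta-\log2)/\beta,\ \phi_\beta/\beta]$ for every $\beta>0$. It therefore equals $\inf_\beta\phi_\beta/\beta$.

For (ii) take $p$ uniform on $[q]$ and $\psi=e^{-\beta\one\{\sigma=\tau\}}$, the Potts antiferromagnet. Here $K_\ell$ is a positive multiple of the identity. Moreover, $q^nZ(\GG)$ lies between $e^{\beta(\mathrm{MC}_q(\GG)-dn/2)}$ and $q^n$ times this number. The same argument applies.\qed

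\end{document}
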